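# Graphs of large girth, Pisier's analyticity conjecture, and expanders in uniformly convex spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We disprove Pisier's 1981 conjecture that symmetric contraction semigroups are analytic on $L_p(X)$ for every K-convex space $X$. The counterexample has type 2 and cotype arbitrarily close to 2. A related construction shows that every expander family with girth tending to infinity embeds coarsely into a uniformly convex Banach space.

## 1. Background and results

### Analyticity

By Stein's theorem, a symmetric Markov semigroup is bounded analytic on $L_p$ for $1<p<\infty$. Pisier conjectured that this remains true on $L_p(X)$ whenever $X$ is K-convex, that is, has nontrivial type. His conjecture also allows nonpositive symmetric contractions. The Markov case is Problem P.4 of [HNVW]. The best previous results are the following.

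- Pisier [P1] proved it for symmetric Markov convolution semigroups on abelian groups. He also proved it for all symmetric Markov semigroups when $X$ is superreflexive; see [X] for quantitative versions.
- Lancien and Le Merdy [LL] proved the discrete-time analogue on abelian groups.
- Arhancet [A] removed positivity on abelian groups, assuming that $X$ is isomorphic to an OK-convex operator space.

**Theorem A.** *For every $q>2$ there are a separable reflexive complex Banach space $X$ of type $2$ and cotype $q$, a compact metrizable group $\mathbb G$, and a strongly continuous symmetric Markov convolution semigroup $(T_t)$ on $\mathbb G$ such that*
$$\|T_t-T_s\|_{L_p(\mathbb G;X)\to L_p(\mathbb G;X)}=2\qquad(s\ne t,\ 1\le p<\infty).$$

An analytic semigroup is norm continuous for $t>0$, so **Pisier's conjecture is false**. The discrete analogue fails too, since $T_1=T_{1/2}^2$ is not a Ritt operator. One cannot take $q=2$, because $X$ would then be isomorphic to a Hilbert space by Kwapień's theorem.

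### Expanders

Connected graphs $G_i$ *embed coarsely* into a Banach space $Z$ if there are maps $f_i:G_i\to Z$ and a function $\omega(t)\to\infty$, independent of $i$, with
$$\omega(d(x,y))\le\|f_i(x)-f_i(y)\|\le d(x,y).$$

Expanders do not embed coarsely into a space whose unit ball embeds uniformly into Hilbert space [O]. Nor do they embed into a subquotient of a $\theta$-Hilbertian space with $\theta>0$ [P2]. Lafforgue [La] and Mendel–Naor [MN] constructed *super-expanders*, which satisfy a Poincaré inequality with values in every uniformly convex space, and therefore embed coarsely into none. It has been a well-known question whether every expander is a super-expander [MN, P2]. Embeddings of expanders into nonlinear CAT(0) spaces were known from work of Gromov and Kondo [K].

**Theorem B.** *Let $G_i$ be finite connected graphs with degrees between $2$ and a fixed $\Delta$, and with girth tending to infinity. For every $\varepsilon\in(0,1)$, they embed coarsely into a separable Banach space $Z$ satisfying*
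$$\|a+b\|^2+\|a-b\|^2\le(2+\varepsilon)(\|a\|^2+\|b\|^2)\qquad(a,b\in Z).\tag{1}$$

Such a space is uniformly non-square. By James [J1] and Enflo [E], it has an equivalent uniformly convex norm. Applying Theorem B to the large-girth Ramanujan graphs of [LPS], and using the results just quoted, we obtain:

**Corollary.** *There is a separable uniformly convex space that coarsely contains an expander family. Its unit ball does not embed uniformly into Hilbert space, and it is not isomorphic to a subquotient of a $\theta$-Hilbertian space for any $\theta>0$. Moreover, no bounded-degree super-expander family has unbounded girth.*

Finally, a short argument settles the commutative setting of [A] without its operator space hypothesis.

**Proposition C.** *Let $\mathbb A$ be a second countable locally compact abelian group, let $X$ be K-convex, and let $1<p<\infty$. Every weak\*-continuous semigroup of selfadjoint contractive Fourier multipliers on $L_\infty(\mathbb A)$ is bounded analytic on $L_p(\mathbb A;X)$.*

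### Method and credits

In both theorems we construct a seminorm that behaves well on forests. We then add a small multiple of an $\ell_r$ norm, which dominates on vectors spread out enough to detect the cycles of the graph.

Section 3 adapts the interpolation approach of Pisier–Xu [PX] to James's nonreflexive spaces of type 2 [J2]. Section 5 uses the analytic family of Pytlik–Szwarc [PS], in the matrix form of Pimsner and Valette, and an analytic continuation idea from [dCH]. Attributions and statements about priority are from memory.

## 2. Conventions

Graphs are finite and simple, with vertex set $V$ and directed edge set $\vec E$. A directed edge $e$ goes from $e^-$ to $e^+$, and its reverse is $\bar e$.

A *path* is a nonbacktracking sequence $(e_0,\dots,e_l)$, so that $e_i^+=e_{i+1}^-$ and $e_{i+1}\ne\bar e_i$. Once an integer $n\ge1$ is fixed, a path is *short* if $l<n$.

A subgraph with fewer edges than the girth is a forest. In particular, if the girth exceeds $2n$, short paths are geodesics and are determined by their end vertices.

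## 3. A space of type 2 attached to a cubic graph

Fix $q>2$ and put $\alpha=\frac12(\frac1q+\frac12)$, so that $1/q<\alpha<1/2$. In this section $C$ denotes constants depending only on $q$.

### 3.1. Fields

Let $G$ be a 3-regular graph of girth greater than $2n$. Let $H$ be a finite-dimensional Hilbert space with a contraction $U$ satisfying $U^n=0$. A *field* is a map $\Phi:\vec E\to H$. The norms $\|\Phi\|_r$ use counting measure. Define
$$A\Phi(f)=U\sum_{e:\ (e,f)\text{ is a path}}\Phi(e),\qquad D=I-A.$$
On every $\ell_r$ we have $\|A\|\le2$ and $\|D\|\le3$. Also $D^{-1}=\sum_{l<n}A^l$. For $j\ge0$ put
$$\kappa_j(\Phi)=\min_{\Phi=\Phi^0+\Phi^1}\left(2^{-j}\|D\Phi^0\|_1+\|\Phi^1\|_\infty\right),\qquad
[\Phi]^2=\sum_{j\ge0}4^{\alpha j}\kappa_j(\Phi)^2.$$

**Lemma 1.**

(a) $\kappa_0(\Phi)=\|\Phi\|_\infty$.

(b) $\kappa_j(\Phi)\le4\cdot2^{-j/r}\|\Phi\|_r$ for $1\le r<\infty$. In particular, $[\Phi]<\infty$.

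(c) The $2^j$-th largest value of $|D\Phi|$ is at most $3\kappa_j(\Phi)$.

*Proof.* The short paths ending with a given edge have distinct first edges. The formula for $D^{-1}$ therefore gives $\|\Phi\|_\infty\le\|D\Phi\|_1$, which implies (a).

For (b), let $t=2^{-j/r}\|\Phi\|_r$ and $\Phi^0=\Phi1_{\{|\Phi|>t\}}$. Then $\|\Phi^0\|_1\le2^jt$ and $\|\Phi-\Phi^0\|_\infty\le t$.

For (c), the average of $|D\Phi|$ over any $2^j$ edges is at most $2^{-j}\|D\Phi^0\|_1+3\|\Phi^1\|_\infty$, for every decomposition of $\Phi$. ∎

### 3.2. Good sets

Call $S\subset\vec E$ *good* if it is invariant under reversal and satisfies the following condition: each edge is the last edge of at most two short paths whose first edge, and no other, belongs to $S$.

Let $\chi$ be multiplication by $1_S$, let $\chi'=I-\chi$, and set
$$Q_S=\sum_{l<n}(\chi'A)^l\chi.$$
Since $I-\chi'A=\chi+\chi'D$ and $(\chi'A)^n=0$,
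$$I-Q_S=\sum_{l<n}(\chi'A)^l\chi'D.\tag{2}$$
Thus $(I-Q_S)\Phi(f)$ is the sum of $U^lD\Phi(e_0)$ over the short paths $(e_0,\dots,e_l=f)$ that avoid $S$.

**Lemma 2.** *If $S$ is good, then $DQ_S\Phi$ is supported in $S$, and*
$$\|Q_S\Phi\|_\infty\le2\|\Phi\|_\infty,\qquad\kappa_j(Q_S\Phi)\le2\kappa_j(\Phi).$$

*Proof.* The first inequality follows from the definition of a good set. Put $Q'=\chi\sum_{l<n}(A\chi')^l$. The identities $Q_S=\chi+\chi'AQ_S$ and $Q'=\chi+Q'A\chi'$ give
$$DQ_S=\chi-\sum_{l<n}\chi A(\chi'A)^l\chi=Q'D.$$
This proves the assertion about supports.

The operator $Q'$ sums over short paths whose last edge, and no other, lies in $S$. By reversal, at most two such paths start with any given edge. Hence $\|DQ_S\Phi\|_1\le2\|D\Phi\|_1$, and the last inequality follows. ∎

**Lemma 3.** *Let $m\ge1$ be an integer, and suppose the girth exceeds $4^nm$.*

(a) *For every set $Z_0$ of at most $m$ vertices, some good set $S$ with $|S|\le12m$ contains all directed edges incident with $Z_0$.*

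(b) *If $m=2^j$, then for every field $\Phi$ some good set $S$ with $|S|\le12m$ satisfies $\|\Phi-Q_S\Phi\|_\infty\le3\kappa_j(\Phi)$.*

*Proof.* (a) Start with $Z=Z_0$, and let $S(Z)$ be the set of directed edges incident with $Z$. Suppose $S(Z)$ is not good. Then three short paths with a common last edge start in $Z$ and have no other vertex in $Z$. Their union is a tree, and their initial vertices are three distinct leaves of it. These leaves span a tripod with at most $3n$ edges, whose branch point is not in $Z$. Add this point to $Z$ and repeat.

Suppose $m$ steps were possible. The $m$ tripods have at most $3nm\le4^nm$ edges, so their union is a forest. The $m$ added vertices have degree 3 in this forest, and all its leaves belong to $Z_0$. This is impossible, since such a forest has more leaves than vertices of degree 3. So the process stops with $|Z|\le2m$ and $|S(Z)|\le12m$.

(b) Take an optimal decomposition $\Phi=\Phi^0+\Phi^1$ for $\kappa_j$, and let $W=\|D\Phi^0\|_1$. Call $f$ *heavy* if the sum of $|D\Phi^0(e_0)|$ over all short paths ending with $f$ exceeds $W/m$.

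Each edge starts fewer than $2^n$ short paths, so at most $2^nm$ edges are heavy. The short paths ending with heavy edges use at most $4^nm$ edges, and hence form a forest $F$.

Give a vertex $v$ the weight $\sum_{e^-=v}|D\Phi^0(e)|$, and root each component of $F$. Repeatedly select a deepest vertex whose remaining subtree has weight greater than $W/m$, put it in $Z_0$, and delete that subtree. At the end $|Z_0|\le m$, and every component of $F-Z_0$ has weight at most $W/m$.

Take $S$ from (a). The short paths that avoid $S$ and end with a given heavy edge lie in one component of $F-Z_0$, and they have distinct first edges. So (2) gives $|(I-Q_S)\Phi^0(f)|\le W/m$ for heavy $f$. For other $f$ this bound holds by definition. Finally, $\|(I-Q_S)\Phi^1\|_\infty\le3\|\Phi^1\|_\infty$ by Lemma 2. ∎

### 3.3. Type and cotype

Let $Y$ be the space of fields with the norm
$$\|\Phi\|_Y^2=[\Phi]^2+4^{-n}\|\Phi\|_2^2.$$

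**Proposition 4.** *If the girth is sufficiently large in terms of $n$ and $q$, then the type $2$ and cotype $q$ constants of $Y$ are at most $C$.*

*Proof.* Regard a tuple $\mathbf\Phi=(\Phi_1,\dots,\Phi_N)$ as one field with values in $H^N$, with $U$ acting diagonally. Let $\epsilon_i$ be independent random signs. We prove
$$[\mathbf\Phi]\le C\Big(\sum_i[\Phi_i]^2\Big)^{1/2}+2^{-n}\|\mathbf\Phi\|_2,\tag{3}$$
$$\max\Big\{\Big(\mathbb E\Big[\sum_i\epsilon_i\Phi_i\Big]^q\Big)^{1/q},\ \Big(\sum_i[\Phi_i]^q\Big)^{1/q}\Big\}\le C[\mathbf\Phi]+2^{-n}\|\mathbf\Phi\|_2.\tag{4}$$

Let $J$ be a large integer, to be chosen in terms of $n$ and $q$ only, and assume the girth exceeds $18\cdot4^n2^J$. For $0\le j\le J$, Lemma 3 gives good sets $S_j$ such that, writing $Q_j=Q_{S_j}$,
$$|S_j|\le12\cdot2^j,\qquad\|\mathbf\Phi-Q_j\mathbf\Phi\|_\infty\le3\kappa_j(\mathbf\Phi).\tag{5}$$

*Proof of (3).* Put $\beta_j=2^{-j}\|DQ_j\mathbf\Phi\|_1$. By Lemmas 1(c) and 2, the field $DQ_j\Phi_i$ is supported in $S_j$, and its $2^l$-th largest value has norm at most $6\kappa_l(\Phi_i)$. By Cauchy–Schwarz,
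$$\beta_j^2\le12\cdot2^{-j}\sum_i\|DQ_j\Phi_i\|_2^2\le C\sum_i\sum_{l\le j+3}2^{l-j}\kappa_l(\Phi_i)^2.$$
Since $2\alpha<1$, it follows that $\sum_{j\le J}4^{\alpha j}\beta_j^2\le C\sum_i[\Phi_i]^2$.

Fix an integer $k_0=k_0(q)$ with $3\cdot2^{-\alpha k_0}\le\frac12$. For $k_0\le j\le J$, (5) gives
$$\kappa_{j-k_0}(\mathbf\Phi)\le2^{k_0}\beta_j+3\kappa_j(\mathbf\Phi).$$
Multiply by $2^{\alpha(j-k_0)}$ and take $\ell_2$ norms in $j$. Estimate the remaining terms of $[\mathbf\Phi]$ by Lemma 1(b) with $r=2$. This yields
$$[\mathbf\Phi]\le C\Big(\sum_i[\Phi_i]^2\Big)^{1/2}+\tfrac12[\mathbf\Phi]+C2^{-(1/2-\alpha)J}\|\mathbf\Phi\|_2.$$
For large $J$ we obtain (3).

*Proof of (4).* We treat together two families of maps $\Lambda:H^N\to H$, indexed by a measure space:

- the maps $h\mapsto\sum_i\epsilon_ih_i$, with the uniform probability on signs;
- the maps $h\mapsto h_i$, with counting measure on $i$.

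In both cases $\|\Lambda h\|_{L_q(H)}\le C|h|$, by the Khintchine–Kahane inequality or because $q\ge2$. These maps intertwine $U$, and hence every $Q_S$.

Write $\mathbf\Phi=\sum_{j=0}^Ju_j+v$, where
$$u_0=Q_0\mathbf\Phi,\qquad u_j=(Q_j-Q_{j-1})\mathbf\Phi,\qquad v=\mathbf\Phi-Q_J\mathbf\Phi.$$
By (5) and Lemmas 1(a) and 2,
$$\sum_j4^{\alpha j}\|u_j\|_\infty^2\le C[\mathbf\Phi]^2.\tag{6}$$

The field $Du_j$ is supported on at most $18\cdot2^j$ edges. By Lemma 3(a), these lie in a good set $S_j'$ of size at most $216\cdot2^j$. By (2), $u_j=Q_{S_j'}a_j$, where $a_j=1_{S_j'}u_j$. Lemma 2, Lemma 1(b) with $r=q$ and $r=1$, and Hölder's inequality give
$$\kappa_k(\Lambda u_j)\le2\kappa_k(\Lambda a_j)\le C\min\{2^{-k/q},\,2^{-k+j(1-1/q)}\}\,\|\Lambda a_j\|_q.$$
The $L_q$ norm of $\|\Lambda a_j\|_q$ is at most $C2^{j/q}\|u_j\|_\infty$. Hence
$$2^{\alpha k}\|\kappa_k(\Lambda u_j)\|_{L_q}\le C\,w_{k-j}\,2^{\alpha j}\|u_j\|_\infty,\qquad w_l=\min\{2^{(\alpha-1/q)l},\,2^{-(1-\alpha)l}\}.$$
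The sequence $w$ is summable over $\mathbb Z$. Minkowski's inequality, Young's convolution inequality and (6) now give
$$\Big\|\Big[\Lambda\sum_ju_j\Big]\Big\|_{L_q}\le C[\mathbf\Phi].$$

For the remainder, fix $r=r(q)$ with $\alpha<1/r<1/2$. Lemma 1(b) gives $[\,\cdot\,]\le C\|\cdot\|_r$. Since $r<q$, Minkowski's inequality gives
$$\|[\Lambda v]\|_{L_q}\le C\|v\|_r\le C\|v\|_\infty^{1-2/r}\|v\|_2^{2/r}.$$
Here $\|v\|_\infty\le12\cdot2^{-J/2}\|\mathbf\Phi\|_2$ by (5) and Lemma 1(b). Also $\|v\|_2\le2^n\|\mathbf\Phi\|_2$ by the definition of $Q_J$. For large $J$ we obtain (4).

*Conclusion.* We have
$$\|\mathbf\Phi\|_2^2=\sum_i\|\Phi_i\|_2^2=\mathbb E\Big\|\sum_i\epsilon_i\Phi_i\Big\|_2^2.$$
So (3) and (4) give type 2.

For cotype, consider the $2^N$-tuple $\mathbf\Theta=(2^{-N/2}\sum_i\epsilon_i\Phi_i)_\epsilon$. The contraction $(h_\epsilon)_\epsilon\mapsto(2^{-N/2}\sum_\epsilon\epsilon_ih_\epsilon)_i$ intertwines $U$ and sends $\mathbf\Theta$ to $\mathbf\Phi$. Applying (3) to $\mathbf\Theta$ therefore gives
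$$[\mathbf\Phi]\le[\mathbf\Theta]\le C\Big(\mathbb E\Big[\sum_i\epsilon_i\Phi_i\Big]^2\Big)^{1/2}+2^{-n}\|\mathbf\Phi\|_2.$$
Together with (4), this gives cotype $q$. ∎

## 4. Proof of Theorem A

The free product of three groups of order 2 is residually finite. So for each $n$ there is a finite group $\Gamma_n$, generated by three involutions, whose Cayley graph has the girth required by Proposition 4.

Take $H=\mathbb C^n$ with orthonormal basis $b_0,\dots,b_{n-1}$, and let $Ub_l=b_{l+1}$, where $b_n=0$. Call the resulting space $Y_n$, and put
$$X=\Big(\bigoplus_nY_n\Big)_{\ell_2}.$$
This space is separable and reflexive, and it has type 2 and cotype $q$.

Let $P_n$ be the simple random walk operator on $L_p(\Gamma_n;Y_n)$, with the uniform probability on $\Gamma_n$. Let
$$\mathcal E=\{a+ib:\ a^2+9b^2<1\}.$$

**Lemma 5.** *For every entire function $R$ and every $\lambda\in\mathcal E$,*
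$$|R(\lambda)|\le\liminf_n\|R(P_n)\|.$$

*Proof.* Define $\varphi(0)=1$, $\varphi(1)=\lambda$, and
$$\tfrac13\varphi(k-1)+\tfrac23\varphi(k+1)=\lambda\varphi(k)\qquad(k\ge1).$$
The characteristic roots satisfy $\lambda=(2z+z^{-1})/3$. If $|z|=\rho\ge1$, the right side lies on the ellipse with semiaxes $(2\rho+\rho^{-1})/3\ge1$ and $(2\rho-\rho^{-1})/3\ge1/3$, and hence outside $\mathcal E$. So both roots have modulus less than 1, and $\varphi\in\ell_2$.

For a vertex $y$, let $\Psi(y)=D^{-1}(b_01_{\{e:\,e^-=y\}})$. This field equals $b_l$ on the last edge of each short path $(e_0,\dots,e_l)$ starting at $y$, and vanishes elsewhere. We have $\kappa_j(\Psi(y))\le3\cdot2^{-j}$ and $\|\Psi(y)\|_2^2=3(2^n-1)$. Hence $\|\Psi(y)\|_{Y_n}\le5$.

For a vertex $x$, choose an edge $e_x$ starting at $x$, and define a functional on $Y_n$ by
$$\xi_x(\Phi)=\langle\Phi(e_x),b_0\rangle+\sum_{f^+=x}\ \sum_{l<n}\varphi(l+1)\langle\Phi(f),b_l\rangle.$$
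Lemma 1(a) gives $\|\xi_x\|\le4\|\varphi\|_2$. Moreover,
$$\xi_x(\Psi(y))=\varphi(d(x,y))\qquad\text{whenever }d(x,y)\le n.$$
By the recurrence, the function $g(y)=\xi_x(\Psi(y))$ satisfies $P_ng=\lambda g$ at all vertices at distance less than $n$ from $x$. Therefore $\xi_x((P_n^k\Psi)(x))=\lambda^k$ for all $k\le n$ and all $x$. For polynomials $R$ of degree at most $n$, it follows that
$$|R(\lambda)|\le20\|\varphi\|_2\,\|R(P_n)\|.$$

Since $\|P_n\|\le1$, Taylor approximation gives $|R(\lambda)|\le20\|\varphi\|_2\liminf_n\|R(P_n)\|$ for every entire $R$. Apply this to $R^k$, take $k$-th roots, and let $k\to\infty$. ∎

Now let $\mathbb G=\prod_{a,n\ge1}\Gamma_n$. The operator $e^{-ta(I-P_n)}$ is convolution by a symmetric probability measure on $\Gamma_n$. Let $T_t$ be convolution by the product of these measures over all pairs of integers $(a,n)$.

Then $(T_t)$ is a symmetric Markov semigroup, and it is contractive on $L_p(\mathbb G;X)$. It is strongly continuous because functions of finitely many coordinates are dense.

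If $\operatorname{Re}\zeta>0$, then $\lambda=1-\zeta/a$ lies in $\mathcal E$ for a sufficiently large integer $a$. Restrict to functions of the coordinate $(a,n)$, and apply Lemma 5 to $R(w)=e^{-ta(1-w)}-e^{-sa(1-w)}$. This gives
$$\|T_t-T_s\|\ge|e^{-t\zeta}-e^{-s\zeta}|.$$
As $\zeta\to i\pi/(t-s)$, the right side tends to 2. The reverse inequality follows from contractivity. ∎

## 5. Proof of Theorem B

The main step is the following statement.

**Proposition 6.** *Given $\Delta$, $\varepsilon\in(0,1)$ and $\tau>0$, there are integers $n,g$ with the following property. If a graph has degrees in $[2,\Delta]$ and girth greater than $g$, then $\mathbb C^V$ has a norm satisfying (1) and*
$$\|\delta_x-\delta_y\|\le\tau\ \text{ if }d(x,y)=1,\qquad\|\delta_x-\delta_y\|\ge\tfrac14\ \text{ if }d(x,y)\ge n.$$

First choose $\theta,u\in(1,2)$ with
$$K:=\max\{2\theta^4,\,2^{2/u}\}<2+\varepsilon.$$
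Then choose $\rho\in(0,1)$ and $\beta,\eta>0$ with
$$\theta^2\big(2(1-\rho)+6\pi\beta\big)+4\eta^2\le\tau^2.\tag{7}$$
The remaining parameters will be chosen in the order $\Omega,n,M,m,L,g$.

### 5.1. Changing the root of a tree

Let $\sigma(z)=\sqrt{1-z^2}$ be the principal branch on the unit disc $\mathbb D$, so that $|\sigma|\le\sqrt2$.

Let $\mathcal T$ be a finite tree with root $o$, and let $c$ be a function on its vertices. We define a vector $J_oc$ of holomorphic functions. Its *root coordinate* is
$$\sum_yc(y)z^{d(y,o)}.$$
It also has one coordinate for each undirected edge. Orient that edge as $e$, pointing toward $o$. The coordinate is
$$\sigma(z)\sum_{y\text{ behind }e}c(y)z^{d(y,e^-)},$$
where "behind $e$" means in the component of $\mathcal T-e$ containing $e^-$.

**Lemma 7.** *There is a connected open set $\Omega$, with $[0,\rho]\subset\Omega\subset\mathbb D$, such that the following holds. For every finite tree and all roots $o,o'$, there is a holomorphic matrix function $R$ with $J_{o'}=RJ_o$ and $\|R(z)\|\le\theta$ on $\Omega$.*

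*Proof.* Suppose first that $o$ and $o'$ are adjacent. Let $a=\sum c(y)z^{d(y,o)}$, summed over the side of the edge containing $o$. Define $b$ in the same way for $o'$.

Moving the root changes only the root coordinate and the coordinate of this edge. They change from $(a+zb,\sigma b)$ to $(za+b,\sigma a)$. This is multiplication by
$$\begin{pmatrix}z&\sigma\\ \sigma&-z\end{pmatrix},$$
which is unitary for real $z$.

In general, let $R$ be the product of these matrices along the geodesic from $o$ to $o'$. Take a vector $x$ with root coordinate $x_0$ and coordinates $x_1,\dots,x_k$ along the geodesic. The successive root coordinates are
$$r_0=x_0,\qquad r_j=zr_{j-1}+\sigma x_j,$$
and the new edge coordinates are $\sigma r_{j-1}-zx_j$. Young's inequality gives $\|(r_j)\|_2\le\sqrt2\|x\|_2/(1-|z|)$. Hence
$$\|R(z)\|\le\frac3{1-|z|},$$
independently of the tree and the roots.

By Cauchy's estimate, all these functions $R$ have uniformly bounded derivatives near $[0,\rho]$. They are unitary on that segment, so a sufficiently thin neighbourhood $\Omega$ works. ∎

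### 5.2. Truncation by a quotient

Let $\mathcal A$ be the Hilbert space of square-integrable holomorphic functions on $\Omega$, with norm
$$\|f\|^2=|f(\rho)|^2+\beta\int_\Omega|f|^2\,d\mathrm{area}.$$
Let $\mathcal A_n$ be the closed subspace of functions vanishing to order at least $n$ at 0.

These subspaces decrease, and their intersection is zero because $\Omega$ is connected. Their orthogonal projections therefore tend strongly to zero. Since $\|1\|_{\mathcal A}\ge1$, we can fix $n$ such that
$$H=\mathcal A/\mathcal A_n\quad\text{satisfies}\quad\|1\|_H\ge\tfrac12.\tag{8}$$

From now on we regard the coordinates of $J_oc$ as elements of $H$, and write $\|J_oc\|$ for the $\ell_2$ sum of their norms. Multiplication by $R$ has norm at most $\theta$ on tuples from $\mathcal A$, and it preserves tuples from $\mathcal A_n$. Passing to the quotient gives
$$\|J_{o'}c\|\le\theta\|J_oc\|.\tag{9}$$

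### 5.3. A seminorm on the graph

For $c\in\mathbb C^V$ and $f\in\vec E$, define
$$Wc(f)=\sigma(z)\sum_{(e_0,\dots,e_l=f)\text{ short}}c(e_0^-)z^l\ \in H.$$
The matrix of $W$ has boundedly many terms in each row and column, each of bounded norm. So there is a constant $M$, depending only on the parameters already chosen, such that
$$\|Wc\|_{\ell_2(\vec E;H)}\le M\|c\|_2.$$

Let $m\ge1$ be an integer, to be fixed in §5.4, and put $L=2mn\Delta^n$. Call $O\subset\vec E$ *coherent* if no path $(e_0,\dots,e_l)$ with at most $L$ edges has both $\bar e_0\in O$ and $e_l\in O$. In other words, nearby edges of $O$ never point away from each other. Define the seminorm
$$\mathcal N(c)=\max_{O\text{ coherent}}\Big(\sum_{f\in O}\|Wc(f)\|_H^2\Big)^{1/2}.$$
Then, with $M$ independent of $m$,
$$\mathcal N(c)\le M\|c\|_2.\tag{10}$$

Let $S\subset V$ with $|S|\le2m$. Let $F$ be the union of the short paths starting in $S$; it has at most $L$ edges. Let $F^+$ be the union of all paths with at most $L$ edges starting at a vertex of $F$. The size of $F^+$ is bounded in terms of $L$ and $\Delta$. Choose $g$ so large that $F^+$ is always a forest.

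Given a choice $\mathbf o=(o_{\mathcal T})$ of a root in each component $\mathcal T$ of $F$, put
$$h_{\mathbf o}(c)^2=\sum_{\mathcal T}\|J_{o_{\mathcal T}}(c|_{\mathcal T})\|^2.$$
This is a Hilbertian seminorm.

**Lemma 8.** *For every $c$ supported in $S$ and every choice of roots $\mathbf o$,*
$$\theta^{-1}h_{\mathbf o}(c)\le\mathcal N(c)\le\theta h_{\mathbf o}(c).$$

*Proof.* The field $Wc$ vanishes outside $F$. Suppose an edge $f$ of a component $\mathcal T$ points toward $o\in\mathcal T$. Then $Wc(f)$ is the corresponding coordinate of $J_o(c|_{\mathcal T})$, because multiples of $z^n$ vanish in $H$.

Let $O$ be coherent. Each edge of $O$ in $\mathcal T$ determines the subtree on its head side. These subtrees intersect pairwise by coherence. By the Helly property for subtrees, they have a common vertex $o'_{\mathcal T}$. Consequently
$$\sum_{f\in O}\|Wc(f)\|^2\le h_{\mathbf o'}(c)^2\le\theta^2h_{\mathbf o}(c)^2$$
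by (9). This proves the upper bound.

For the lower bound, root each component of $F^+$ at a leaf. These roots lie outside $F$, since every vertex of $F$ has degree at least 2 in $F^+$. Let $O$ consist of the edges of $F$, directed toward these roots. A path with at most $L$ edges that starts in $F$ stays in the forest $F^+$. Hence $O$ is coherent.

Within $\mathcal T$, the edges of $O$ point toward the vertex $o'_{\mathcal T}$ nearest the root. This vertex has an incident edge outside $F$. By the definition of $F$, its distance in $\mathcal T$ from $S\cap\mathcal T$ is therefore at least $n$. So the root coordinate of $J_{o'_{\mathcal T}}(c|_{\mathcal T})$ vanishes in $H$. It follows that
$$\mathcal N(c)\ge h_{\mathbf o'}(c)\ge\theta^{-1}h_{\mathbf o}(c).\qquad∎$$

### 5.4. Proof of Proposition 6

Define
$$\|c\|^2=\mathcal N(c)^2+\eta^2\|c\|_u^2.$$

*Distances.* Apply Lemma 8 with $S=\{x,y\}$, rooting the component of $x$ at $x$.

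If $x$ and $y$ are adjacent, all coordinates of $J_x(\delta_x-\delta_y)$ vanish except for $1-z$ and $-\sigma$. Their squared norms in $\mathcal A$, and hence in $H$, sum to at most $2(1-\rho)+6\pi\beta$. By (7), $\|\delta_x-\delta_y\|\le\tau$.

If $d(x,y)\ge n$, the root coordinate at $x$ equals 1 in $H$. By (8), $\|\delta_x-\delta_y\|\ge1/(2\theta)\ge1/4$.

*Inequality (1).* Suppose $\|a\|^2+\|b\|^2=1$. Then $\|a\|_u,\|b\|_u\le1/\eta$. Let $S$ consist of the positions of the $m$ largest coordinates of $|a|$ and the $m$ largest coordinates of $|b|$. Put $a'=1_Sa$ and $b'=1_Sb$.

Outside $S$ we have $|a|\le m^{-1/u}\|a\|_u$, so $\|a-a'\|_2\le m^{1/2-1/u}\|a\|_u$. The same holds for $b$. By (10),
$$\mathcal N(a-a'),\ \mathcal N(b-b')\le\gamma:=M\eta^{-1}m^{1/2-1/u}.$$
Lemma 8 and the parallelogram law give
$$\mathcal N(a'+b')^2+\mathcal N(a'-b')^2\le2\theta^4\big(\mathcal N(a')^2+\mathcal N(b')^2\big).$$
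If $\gamma\le1$, replacing $a',b'$ by $a,b$ introduces an error of at most $C_0\gamma$, where $C_0$ is an absolute constant. Clarkson's inequality gives
$$\|a+b\|_u^2+\|a-b\|_u^2\le2^{2/u}\big(\|a\|_u^2+\|b\|_u^2\big).$$
Adding the two estimates, we obtain
$$\|a+b\|^2+\|a-b\|^2\le K+C_0\gamma.$$
Since $u<2$ and $M$ does not depend on $m$, we can fix $m$ so that $\gamma\le1$ and $K+C_0\gamma\le2+\varepsilon$. This determines $L$ and $g$. ∎

### 5.5. The coarse embedding

For each $k\ge1$, apply Proposition 6 with $\tau=2^{-k}$, obtaining $n_k$ and $g_k$. Fix a base vertex $x_i$ in each $G_i$.

If $G_i$ has girth greater than $g_k$, let $Z_{i,k}$ be the resulting normed space and put $f_{i,k}(x)=\delta_x-\delta_{x_i}$. Otherwise put $Z_{i,k}=\{0\}$ and $f_{i,k}=0$.

The space $Z=(\bigoplus_{i,k}Z_{i,k})_{\ell_2}$ is separable and satisfies (1). The maps $f_i=(f_{i,k})_k:G_i\to Z$ are 1-Lipschitz, since $\sum_k4^{-k}\le1$.

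Choose $R_k$ larger than $k$, than $n_k$, and than the diameters of the finitely many $G_i$ with girth at most $g_k$. Then
$$\|f_i(x)-f_i(y)\|\ge\tfrac14\sqrt{\#\{k:\ R_k\le d(x,y)\}}.$$
The right side tends to infinity with $d(x,y)$, uniformly in $i$. This proves Theorem B. ∎

## 6. Proof of Proposition C

We use two results from [P1], both also quoted in [A].

- **Pisier's projection lemma.** For K-convex $X$ and $1<p<\infty$, there are an integer $k$ and a constant $c<2^k$ such that $\|\prod_{j=1}^k(I-E_j)\|\le c$ for all commuting contractive projections $E_1,\dots,E_k$ on any space $L_p(\Omega;X)$.
- **Beurling's criterion.** A strongly continuous contraction semigroup with $\sup_t\|(I-T_t)^k\|<2^k$ is bounded analytic.

Let $\nu$ be a symmetric probability measure on a second countable locally compact abelian group $\mathbb B$, and let $C_\nu$ be convolution by $\nu$. Give $\mathbb B\times\mathbb B^k$ the product of Haar measure and $\nu^{\otimes k}$. Let $E_j$ integrate out the variable $s_j$. The maps
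$$\iota f(x,s)=f\Big(x+\sum_js_j\Big),\qquad\pi\Phi(x)=\int\Phi\Big(x-\sum_js_j,\,s\Big)\,d\nu^{\otimes k}(s)$$
are contractions between the $X$-valued $L_p$ spaces. For $I\subset\{1,\dots,k\}$ we have $\pi(\prod_{j\in I}E_j)\iota=C_\nu^{2|I|}$. Expanding the product gives Pisier's bound
$$\|(I-C_\nu^2)^k\|\le c.$$

Now $T_{t/2}$ is convolution by a measure $\mu=h|\mu|$ on $\mathbb A$, with $\|\mu\|\le1$ and $|h|=1$. By selfadjointness, $|\mu|$ is symmetric and $h(-x)=\overline{h(x)}$ almost everywhere.

On $\mathbb B=\mathbb A\times\mathbb T$, let $\nu$ be the image of $|\mu|$ under $x\mapsto(x,h(x))$, plus $1-\|\mu\|$ times the Haar probability of $\{0\}\times\mathbb T$. This is a symmetric probability measure. The isometry $f(x)\mapsto\bar\zeta f(x)$, where $\zeta\in\mathbb T$, intertwines $T_{t/2}$ with $C_\nu$. Therefore
$$\|(I-T_t)^k\|_{L_p(\mathbb A;X)\to L_p(\mathbb A;X)}\le c<2^k\qquad(t>0).$$
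The semigroup is contractive on $L_p(\mathbb A;X)$, and it is strongly continuous by density of $L_p(\mathbb A)\otimes X$. Beurling's criterion completes the proof. ∎
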